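# Schauder estimates up to characteristic points for Monge–Ampère and Hessian equations in Carnot groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We solve the Dirichlet problem for the horizontal Monge–Ampère equation, and for the Hessian equations of Caffarelli, Nirenberg and Spruck, in an arbitrary Carnot group. Under a convexity condition on the boundary, the solution is smooth away from the characteristic set. Its second horizontal derivatives are Hölder continuous on the whole closed domain, characteristic points included. In groups of step two the convexity condition is also necessary.

**Contents.** 1. Introduction. 2. Notations and known results. 3. A small perturbation theorem. 4. Estimates near the characteristic set. 5. Estimates away from the characteristic set. 6. Solution of the Dirichlet problem.

## 1. Introduction

### 1.1. Aim of this work

This paper constructs classical solutions of fully nonlinear subelliptic equations, with Schauder estimates on the entire boundary.

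Baldi, Citti and Cupini [BCC] established boundary Schauder estimates for sub-Laplacians on a class of Carnot groups. They named nonlinear equations as the motivation, and their estimates exclude characteristic points. In Euclidean space, the central nonlinear boundary estimate is that of Caffarelli, Nirenberg and Spruck [CNS1, CNS3] and Krylov [Kr], which yields classical solutions of the Monge–Ampère and Hessian equations. We prove its analogue in every Carnot group.

The Euclidean proof breaks down in two places. First, it bounds second derivatives by their boundary values. At a characteristic point the equation says nothing about the double normal derivative, and such points cannot be avoided: in a Heisenberg group every domain diffeomorphic to a ball has them. Second, it passes from bounded to Hölder continuous second derivatives through the Krylov–Safonov inequality, whose classical proof needs ellipticity in all directions. Both steps are replaced here. No Harnack inequality for horizontal operators with measurable coefficients is used.

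### 1.2. Carnot groups and Hessian operators

Let $\mathbb G$ be a non-abelian Carnot group with Lie algebra $V^1\oplus\dots\oplus V^\kappa$. Let $X_1,\dots,X_m$ be left invariant fields forming an orthonormal basis of $V^1$, and let $d$ be the Carnot–Carathéodory distance. The horizontal gradient and Hessian are
$$\nabla u=(X_1u,\dots,X_mu),\qquad \nabla^2u=\big(\tfrac12(X_iX_j+X_jX_i)u\big)_{i,j}.$$
Euclidean derivatives in exponential coordinates are denoted by $D$. The space $C_H^{k,\beta}$ consists of the functions whose horizontal derivatives of order at most $k$ are bounded and $\beta$-Hölder continuous for $d$.

Let $\Gamma$ be an open convex cone of symmetric $m\times m$ matrices which contains the positive definite ones and is not the whole space. We consider $F\in C^\infty(\Gamma)\cap C(\overline\Gamma)$ such that:

- $\Gamma$ and $F$ are invariant under orthogonal conjugation;
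- $F$ is concave, homogeneous of degree one, positive in $\Gamma$ and zero on $\partial\Gamma$;
- the derivative $F'(M)$ is positive definite for every $M\in\Gamma$.

The main example is $F=\det^{1/m}$ on the positive definite cone. Others are $\sigma_k^{1/k}$ and $(\sigma_k/\sigma_l)^{1/(k-l)}$, $l<k$, on the Gårding cone $\Gamma_k$. A function is *admissible* if its horizontal derivatives up to order two are continuous and $\nabla^2u\in\Gamma$.

### 1.3. Schauder estimates at the boundary

Let $\Omega=\{\rho<0\}$ be a bounded domain, where $\rho$ is smooth and $D\rho\ne0$ on $\partial\Omega$. Its characteristic set is $\Sigma=\{x\in\partial\Omega:\nabla\rho(x)=0\}$. We study
$$F(\nabla^2u)=f\ \text{ in }\Omega,\qquad u=\varphi\ \text{ on }\partial\Omega. \tag{1.1}$$
We call $\Omega$ *$\Gamma$-convex* if for every $x\in\partial\Omega$ there is $R>0$ with
$$\nabla^2\rho(x)+R\,\nabla\rho(x)\otimes\nabla\rho(x)\in\Gamma. \tag{1.2}$$
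This does not depend on the choice of $\rho$. Off $\Sigma$ it is the horizontal form of the condition in [CNS3]. On $\Sigma$ it reads $\nabla^2\rho\in\Gamma$.

**Theorem 1.1.** *Let $\Omega$ be $\Gamma$-convex. There is $\alpha\in(0,1/2]$, depending only on $\mathbb G,\Gamma,\Omega$, with the following property. For all $f,\varphi\in C^\infty(\overline\Omega)$ with $f>0$ on $\overline\Omega$, problem (1.1) has a unique admissible solution $u\in C(\overline\Omega)$. It belongs to $C_H^{2,\alpha}(\overline\Omega)\cap C^\infty(\overline\Omega\setminus\Sigma)$, and*
$$\|u\|_{C_H^{2,\alpha}(\overline\Omega)}+\sup_\Omega|Du|\le C.$$
*The constant depends only on $\mathbb G,F,\Omega$, $\min f$, and bounds for finitely many derivatives of $f$ and $\varphi$.*

Nothing is assumed on the step of $\mathbb G$ or on the size and structure of $\Sigma$. Every Carnot group contains domains which are $\Gamma$-convex for all $\Gamma$. An example is $\{|z|^2+\varepsilon|x'|^2<\varepsilon\}$ for small $\varepsilon$, where $z$ collects the coordinates of the first layer and $x'$ the others.

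In step two, horizontal lines are Euclidean lines. Hence Euclidean uniform convexity implies (1.2), and we obtain the following.

**Corollary 1.2.** *Let $\mathbb G$ have step two, for instance $\mathbb G=\mathbb H^n$. Let $\Omega$ be a smooth bounded domain with positive Euclidean principal curvatures, and let $f>0$ and $\varphi$ be smooth on $\overline\Omega$. Then the problem $\det\nabla^2u=f$, $u|_{\partial\Omega}=\varphi$, has a unique horizontally convex classical solution. It lies in $C_H^{2,\alpha}(\overline\Omega)\cap C^\infty(\overline\Omega\setminus\Sigma)$.*

In step two the hypothesis of Theorem 1.1 is exactly the right one.

**Theorem 1.3.** *Let $\mathbb G$ have step two. Suppose that (1.1) with $f=1$, $\varphi=0$ has an admissible solution whose horizontal derivatives up to order two are continuous on $\overline\Omega$. Then $\Omega$ is $\Gamma$-convex.*

For example, (1.2) fails at the poles of the Korányi ball, so the conclusion of Theorem 1.1 is false on that domain. We do not claim necessity in higher step, or an optimal value of $\alpha$.

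The linear theory began with Jerison. He proved Schauder estimates at non-characteristic points of $\mathbb H^n$ [J1], and showed that at characteristic points their validity depends on the shape of the boundary [J2]. After [BCC], Banerjee, Garofalo and Munive [BGM] obtained non-characteristic estimates of all orders in all Carnot groups. We use their theorem. Abedin and Tralli [AT] proved boundary estimates for non-divergence operators in $\mathbb H^n$, including a second order expansion at the characteristic point of a half space.

For the horizontal Monge–Ampère operator, comparison principles go back to Gutiérrez–Montanari [GM] and Garofalo–Tournier [GaT]. Viscosity solutions of fully nonlinear subelliptic equations were studied by Wang [W] and, for the Monge–Ampère Dirichlet problem, by Bardi–Mannucci [BM]. Goffi [Go] obtained interior estimates under geometric conditions, and [Ne] treats higher regularity of solutions that are already sufficiently regular. To our knowledge, the existence of classical solutions of the horizontal Monge–Ampère problem was not known even in $\mathbb H^1$.

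### 1.4. Structure of the paper and sketch of the proofs

Section 2 recalls the known results and introduces the length scale $s=(|\nabla\rho|^2+|\rho|)^{1/2}$. At this scale the boundary is uniformly non-characteristic.

Section 3 proves an interior and boundary version of Savin's small perturbation theorem [Sa]. Savin's measure estimate is replaced by a potential barrier in the manner of Landis [La], an idea used in $\mathbb H^n$ in [GuT, AT]. The point is that the Hessian of this barrier is bounded by an arbitrarily small power of the Lipschitz constant of the solution. A very weak gradient bound therefore suffices.

In Section 4 the barrier $\rho s^\alpha$ shows that near $\Sigma$ the solution is a small perturbation of an explicit function. This gives all the estimates near $\Sigma$ before any global bound on second derivatives is known.

Section 5 treats the rest of the domain. We differentiate along right invariant fields, as in [DGP], and adapt the boundary arguments of Guan [Gu] and Trudinger [Tr]. This gives a one-sided bound for all Euclidean second derivatives. It implies a Hamilton–Jacobi inequality for the derivatives along $V^2$, which turn out to be equicontinuous. Blow-ups of the solution then depend on the first layer only, and the Euclidean Evans–Krylov theorem applies to them.

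Section 6 concludes by the continuity method in weighted spaces, and proves Theorem 1.3.

## 2. Notations and known results

### 2.1. The subriemannian structure

We identify $\mathbb G$ with $\mathbb R^n$ by exponential coordinates, and write $z\in\mathbb R^m$ for those of the first layer. Let $|x|$ be the Euclidean norm, $\|x\|=d(0,x)$, $\delta_r$ the dilations and $Q\geq4$ the homogeneous dimension. Metric balls are $B(x,r)$ and $B_r=B(0,r)$. The degree of a polynomial is its weighted degree. We set
$$g_{x,r}(y)=g(x\,\delta_ry),\qquad X_\xi=\sum\xi_iX_i,\qquad \xi\odot\eta=\tfrac12(\xi\otimes\eta+\eta\otimes\xi),\qquad a:M=\operatorname{tr}(aM).$$

Since $\nabla^2u(\xi,\xi)=X_\xi^2u$, we have $\nabla^2u\le0$ at an interior maximum. The coordinates of the first two layers have zero horizontal Hessian, and $\nabla^2|z|^2=2I$.

Right invariant fields commute with the $X_i$ and span each tangent space. If a right invariant $Y$ agrees with $X_\xi$ at $x$, the two fields have the same integral curve through $x$. Hence
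$$Y^2u(x)=\nabla^2u(x)(\xi,\xi). \tag{2.1}$$

For $M\in\Gamma$ and $M'\in\overline\Gamma$, the assumptions on $F$ give $M+M'\in\Gamma$ and
$$F(M+M')\ge F(M)+F(M'),\quad F'(M):M=F(M),\quad F'(M):M'\ge F(M'),\quad \operatorname{tr}M>0. \tag{2.2}$$
The last property follows by averaging over the orthogonal group.

We write $\|v\|_{k,\beta;E}$ for the norm in $C_H^{k,\beta}(E)$ and $[v]_{k,\beta;E}$ for the Hölder seminorm of the derivatives of order $k$. The sum of the sup norms of the horizontal derivatives of order at most $k$ is $\|v\|_{k;E}$.

### 2.2. Linear and Euclidean estimates

A *standard domain* is a set $\mathcal D=B_1\cap\{\psi<0\}$ of one of two kinds. Either $\psi\equiv-1$, or $\psi$ is smooth, with given bounds on its derivatives and a given positive lower bound on $|\nabla\psi|$. We put $\mathcal D_r=\mathcal D\cap B_r$.

Moving a distance $\ell$ in the horizontal direction $-\nabla\psi$ takes a point of $\mathcal D$ to distance at least $c\ell$ from $\{\psi=0\}$. So nearby points can be joined in $\mathcal D$ by horizontal curves of comparable length, and the usual interpolation inequality holds. For $B(y,2r)\subset B_1$ and $0<\ell\le cr$,
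$$\|v\|_{j;\mathcal D\cap B(y,r)}\le C\ell^\beta[v]_{j,\beta;\mathcal D\cap B(y,2r)}+C\ell^{-j}\sup|v|. \tag{2.3}$$

**Theorem 2.1** ([Fo, Xu] in the interior, [BGM] at the boundary). *Let $k\ge0$, $\beta\in(0,1)$, and let $\mathcal D$ be a standard domain. Let $a$ be symmetric, with $\Lambda^{-1}I\le a\le\Lambda I$ and $\|a\|_{k,\beta;\mathcal D}\le\Lambda$. Suppose that $v\in C(\overline{\mathcal D})$ vanishes on $\{\psi=0\}$, that $\nabla v\in L^2(\mathcal D)$, and that $v$ is a classical solution of $a:\nabla^2v=g\in C_H^{k,\beta}(\mathcal D)$. Then*
$$\|v\|_{k+2,\beta;\mathcal D_{1/2}}\le C\big(\|g\|_{k,\beta;\mathcal D}+\sup|v|\big),$$
*where $C$ depends only on $\mathbb G,k,\beta,\Lambda$ and the bounds on $\psi$.*

For constant $a$ we use two further facts. The fundamental solution of $-a:\nabla^2$ is comparable to $\|x\|^{2-Q}$, with constants depending only on $\mathbb G$ and $\Lambda$ [BLU]. The open sets on which the Dirichlet problem is solvable for all continuous data form a basis of the topology [Bo].

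The next result follows by scaling from the Euclidean interior and boundary $C^{2,\beta}$ estimates; see [CC, Theorem 6.6], [Kr] and [SS].

**Theorem 2.2.** *Let $\widetilde F$ be concave and uniformly elliptic. Let $U$ be a continuous viscosity solution of $\widetilde F(D^2U)=0$, either in $\mathbb R^m$, or in a half space with $U=0$ on its boundary. If $|U|\le C(1+|z|^2)$, then $U$ is a polynomial of degree at most two.*

### 2.3. The natural scale near the characteristic set

Until the proof of Theorem 1.3, $\Omega$ is $\Gamma$-convex.

**Lemma 2.3.** *The defining function can be chosen so that $\nabla^2\rho-2\mu I\in\Gamma$ on $\overline\Omega$ for some $\mu>0$.*

*Proof.* By compactness, one $R$ works in (1.2) near all of $\partial\Omega$. Then $\rho_1=e^{R\rho}-1$ is admissible on $\{-3c\le\rho_1\le0\}$ for some $c>0$. Choose $\varepsilon>0$ with $\varepsilon|z|^2<c/2$ on $\overline\Omega$. Take a convex regularized maximum of $\rho_1$ and $\varepsilon|z|^2-2c$ which equals the maximum when the two differ by at least $c/2$. It is negative in $\Omega$, equals $\rho_1$ near $\partial\Omega$, and equals $\varepsilon|z|^2-2c$ where $\rho_1\le-3c$. Elsewhere its Hessian is at least a convex combination of two elements of $\Gamma$. ∎

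Fix this $\rho$, extended so that it is positive outside $\overline\Omega$ and constant outside a compact set. Define
$$s=(|\nabla\rho|^2+|\rho|)^{1/2}.$$
This function is $d$-Lipschitz and vanishes exactly on $\Sigma$. In $\Omega$ the function $s^2$ is smooth and $|\nabla s^2|\le Cs$. Hence $|\nabla s|\le C$ and $|\nabla^2s|\le C/s$.

**Lemma 2.4.** *There is $\alpha\in(0,1/2]$ such that $\rho_\alpha=\rho s^\alpha$ satisfies $\nabla^2\rho_\alpha-\mu s^\alpha I\in\Gamma$ in $\Omega$.*

*Proof.* We have
$$\nabla^2\rho_\alpha=s^\alpha\nabla^2\rho+2\alpha s^{\alpha-1}\nabla\rho\odot\nabla s+\alpha\rho s^{\alpha-2}\big(s\nabla^2s+(\alpha-1)\nabla s\otimes\nabla s\big).$$
Since $|\nabla\rho|\le s$ and $|\rho|\le s^2$, the last two terms have norm at most $C\alpha s^\alpha$. Choose $C\alpha\le\mu$. ∎

This is the exponent of Theorem 1.1.

Fix a small $c_0>0$. Let $x\in\overline\Omega\setminus\Sigma$ and $r\le c_0s(x)$. Then $s$ is comparable to $s(x)$ on $B(x,r)$. If this ball meets $\partial\Omega$, then so is $|\nabla\rho|$. In that case $\psi=\rho_{x,r}/(rs(x))$ satisfies
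$$|\nabla\psi|\approx1,\qquad |X^I\psi|\le C_I\,r/s(x)\quad\text{for }|I|\ge2. \tag{2.4}$$
So $\Omega\cap B(x,r)$ always rescales to a standard domain, with uniform bounds.

Let $\mathcal H^k_\gamma$ be the Banach space with norm
$$\sup_{x\in\overline\Omega\setminus\Sigma}\ s(x)^{-\gamma}\,\|g_{x,c_0s(x)}\|_{k,1/2},$$
each norm being taken on the corresponding standard domain. Decreasing $c_0$ gives an equivalent norm.

Finally we define an approximate solution. Extend $f$ and $\varphi$ smoothly near $\overline\Omega$. By (2.2), the function $\lambda\mapsto F(\nabla^2\varphi+\lambda\nabla^2\rho)$ is defined on a half line, on which it increases from $0$ to $\infty$ with positive derivative. So there is a smooth function $\lambda(x)$ such that
$$A_0:=\nabla^2\varphi+\lambda\nabla^2\rho\in\Gamma,\qquad F(A_0)=f.$$
Set $u_0=\varphi+\lambda\rho$. Then
$$\nabla^2u_0=A_0+E,\qquad E=2\nabla\lambda\odot\nabla\rho+\rho\nabla^2\lambda\in\mathcal H^k_1\ \text{ for every }k. \tag{2.5}$$
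In particular $|E|\le Cs$.

## 3. A small perturbation theorem

### 3.1. Improvement of flatness

Fix a compact set $\mathcal K\subset\Gamma$ and a number $N\ge4$.

**Definition 3.1.** A configuration $(\psi,A,f,v)$ on $\mathcal D=B_1\cap\{\psi<0\}$ is *$(\varepsilon,\sigma,N)$-flat* if the following hold.

1. Either $\psi\equiv-1$ (interior case), or $\psi$ is smooth with $\psi(0)=0$, $|\nabla\psi(0)|=1$ and $|X^I\psi|\le\sigma$ in $B_1$ for $|I|=2,3$ (boundary case).
2. The matrix field $A$ and the function $f$ are smooth in $B_1$, with $A(0)\in\mathcal K$, $|F(A(0))-f(0)|\le\sigma\varepsilon$ and $|\nabla A|+|\nabla f|\le\sigma\varepsilon$.
3. The function $v$ vanishes continuously on $\{\psi=0\}$. In $\mathcal D$ it is a classical solution of $F(A+\nabla^2v)=f$, with $A+\nabla^2v\in\Gamma$, and
$$|v|\le\varepsilon,\qquad|\nabla v|\le\varepsilon^{-N}.$$

**Lemma 3.2.** *There are $C_0$ and $\vartheta\in(0,1/8)$ with $(1+C_0)\vartheta^{1/2}\le1$ such that the following holds when $\varepsilon,\sigma$ are small, depending on $\mathbb G,F,\mathcal K,N$. For every flat configuration there is a smooth $P$, vanishing on $\{\psi=0\}$, such that*
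$$|v-P|\le\varepsilon\vartheta^{5/2}\ \text{ in }\mathcal D_\vartheta,\qquad F(A(0)+\nabla^2P(0))=f(0),$$
$$|\nabla P|+|\nabla^2P|\le C_0\varepsilon,\qquad|\nabla\nabla^2P|\le C_0\sigma\varepsilon\quad\text{in }B_1.$$
*In the interior case $P$ is a polynomial of degree at most two.*

*Proof.* Take any sequence of flat configurations with $\varepsilon_j,\sigma_j\to0$. It suffices to prove the conclusion along a subsequence, with $C_0$ and $\vartheta$ depending only on $\mathbb G,F,\mathcal K$. We may assume that all configurations belong to the same case and that $A_j(0)\to A_*$. Put $w_j=v_j/\varepsilon_j$, and
$$L_j=F'(A_j(0)):\nabla^2,\qquad L_*=F'(A_*):\nabla^2.$$

*Step 1: test functions.* Suppose $w_j-\phi$ has a local minimum at an interior point where $|\nabla^2\phi|\le\varepsilon_j^{-1/4}$. There $F(A_j+\varepsilon_j\nabla^2\phi)\le f_j$, so Taylor's formula gives
$$L_j\phi\le C(\sigma_j+\varepsilon_j^{1/2})=o(1). \tag{3.1}$$
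The same statement holds for $-w_j$.

*Step 2: decay of oscillation.* We claim that there are $\tau,c\in(0,1)$ with the following property. Fix $r,\omega>0$ and let $j$ be large. If $B(x,4r)$ lies in the $j$-th domain and $\operatorname{osc}_{B(x,r)}w_j\le\omega$, then $\operatorname{osc}_{B(x,\tau r)}w_j\le(1-c)\omega$.

Rescale $w_j$ to a function $W$ with $0\le W\le1$ on $B_1$. Replacing $W$ by $1-W$ if necessary, we may assume that $W\ge1/2$ on half of $B_\tau$. Take Lipschitz functions $\zeta,\chi$ with values in $[0,1]$ such that:

- $\zeta=1$ on $B_\tau$, and $\zeta$ is supported in $B_{2\tau}$;
- $\chi=0$ on $[0,1/4]$ and $\chi=1$ on $[1/2,1]$.

Let $U$ be the potential of $g=\zeta\chi(W)$, so that $L_jU=-g$. For $\tau\le1/4$, the bounds on the fundamental solution give
$$U\ge c_1\tau^2\ \text{ on }B_\tau,\qquad U\le C_1\tau^2\ \text{ on }B_1,\qquad U\le C_1\tau^Q\ \text{ on }\partial B_1.$$
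Fix $\tau$ with $C_1\tau^2<1/4$ and $C_1\tau^Q\le c_1\tau^2/2$.

The function $g$ is bounded by $1$ and has Lipschitz constant at most $C_{r,\omega}\varepsilon_j^{-N-1}$. Theorem 2.1 with $\beta=1/(8N+8)$ therefore gives
$$|\nabla^2U|\le C_{r,\omega}\,\varepsilon_j^{-1/8}.$$
Consider
$$\phi=U-C_1\tau^Q-\tfrac14c_1\tau^2(1-|z|^2).$$
We have $\phi<1/4$ in $B_1$ and $\phi\le0$ on $\partial B_1$. At a positive maximum of $\phi-W$ we would have $W<1/4$. There $g=0$, so $L_j\phi$ is at least a positive constant. After scaling back, this contradicts (3.1) for large $j$. Thus $W\ge\phi\ge c_1\tau^2/4$ on $B_\tau$, which proves the claim.

*Step 3: the limit.* In the boundary case we may assume that $\psi_j\to\nu\cdot z$ uniformly, with $|\nu|=1$. For $p\in B_{3/4}$ with $\psi_j(p)=0$, set
$$\phi=K_1|p^{-1}x|^2+K_2(1-e^{\psi_j}).$$
Choose $K_1$ so that $\phi\geq1$ on the part of $\partial B(p,1/4)$ where $\psi_j\le0$. Then choose $K_2$ so that $L_j\phi\le-1$. Step 1 gives $|w_j|\le\phi$ in the part of the domain inside $B(p,1/4)$. Consequently $|w_j|\le C|\psi_j|$ in $\mathcal D_{1/2}$. Extend $w_j$ by zero.

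This bound and the iteration of Step 2 show that a subsequence of $w_j$ converges locally uniformly in $B_{1/2}$ to a continuous $w$. By (3.1), $w$ is a viscosity solution of $L_*w=0$ in the limit domain. On a small regular open set, compare $w$ with $h\pm\eta|z|^2$, where $h$ solves $L_*h=0$ with boundary values $w$. Letting $\eta\to0$ gives $w=h$, so $w$ is smooth. In the boundary case $|w|\le C|\nu\cdot z|$, so $\nabla w$ is locally bounded up to the boundary.

By Theorem 2.1, $w$ is smooth up to the boundary near $0$, with uniform bounds. Its Taylor polynomial $P_*$ of degree two has coefficients bounded by $C$ and satisfies
$$L_*P_*=0,\qquad |w-P_*|\le C\|x\|^3.$$
In the boundary case $P_*=q(z)\,\nu\cdot z$ with $q$ affine.

*Step 4: conclusion.* In the interior case set $P_j=\varepsilon_j(P_*+t_j|z|^2)$. In the boundary case set $P_j=\varepsilon_j(q+t_j\,\nu\cdot z)\psi_j$. For bounded $t_j$,
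$$F(A_j(0)+\nabla^2P_j(0))-f_j(0)=\varepsilon_j(c_*t_j+o(1)),\qquad c_*>0.$$
Hence we can choose $t_j\to0$ so that the left side vanishes. The derivative bounds hold with a uniform $C_0$, because horizontal derivatives of order three of $P_j$ vanish in the interior case and contain a factor $X^I\psi_j$, $|I|\in\{2,3\}$, in the boundary case. Finally $|v_j-P_j|\le\varepsilon_j(C\vartheta^3+o(1))$ on $\mathcal D_\vartheta$. Choose $\vartheta$ small. ∎

### 3.2. Estimates for flat solutions

**Proposition 3.3.** *If $\varepsilon,\sigma$ are small, depending on $\mathbb G,F,\mathcal K,N$, every flat configuration satisfies $|\nabla^2v|\le C\varepsilon$ in $\mathcal D_{1/4}$.*

*Proof.* Use Lemma 3.2 with $N+2$ and a compact neighborhood of $\mathcal K$. We apply two operations.

*Zooming* replaces the configuration by
$$\big(\vartheta^{-1}\psi_{0,\vartheta},\ (A+\nabla^2P)_{0,\vartheta},\ f_{0,\vartheta},\ \vartheta^{-2}(v-P)_{0,\vartheta}\big),$$
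keeping $\psi\equiv-1$ in the interior case. The new configuration is $(\varepsilon\vartheta^{1/2},\sigma,N)$-flat. Indeed,
$$\vartheta(1+C_0)\sigma\varepsilon\le\sigma\varepsilon\vartheta^{1/2},\qquad \vartheta^{-1}(\varepsilon^{-N}+C_0\varepsilon)\le(\varepsilon\vartheta^{1/2})^{-N}.$$
Zooming can be repeated indefinitely, and the total change in $A$ is $O(\varepsilon)$.

*Recentering* rescales the configuration from a ball $B(x,r)\subset B_1$ to $B_1$. Here $\vartheta/2\le r\le1/2$, and either $B(x,r)\subset\mathcal D$ or $\psi(x)=0$. After normalizing $\psi$, the result is $(C\varepsilon,\sigma,N+1)$-flat.

In the interior case, $j$ zooms give a polynomial $\Pi_j$ of degree at most two with $|\nabla^2\Pi_j|\le C\varepsilon$ and $|v-\Pi_j|\le\varepsilon\vartheta^{5j/2}$ on $B_{\vartheta^j}$. Second difference quotients along horizontal lines then give $|\nabla^2v(0)|\le C\varepsilon$. Recentering gives the same bound on $B_{1/4}$.

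In the boundary case, let $x\in\mathcal D_{1/4}$. Recenter, with radius $1/2$, at a point of $\{\psi=0\}$ nearest to $x$. Now $\|x\|\le1/2$ and $B(x,\|x\|)\subset\mathcal D$. Zoom $j$ times, where $\vartheta^{j+1}<2\|x\|\le\vartheta^j$, and recenter on the image of $B(x,\|x\|)$. This is an interior $(C\varepsilon,\sigma,N+2)$-flat configuration, so its Hessian at the center is $O(\varepsilon)$. All operations preserve $A+\nabla^2v$ and change $A$ by $O(\varepsilon)$ in total. Hence $|\nabla^2v(x)|\le C\varepsilon$. ∎

**Proposition 3.4.** *Let $k\ge0$. Suppose in addition that $\mathcal D$ is a standard domain, that $\|A\|_{k+1}+\|f\|_{k+1}\le\Lambda$, and that $v\in C_H^{k+2,1/2}(\mathcal D)$. If $\varepsilon$ is small, depending also on $k$ and these bounds, then*
$$\|v\|_{k+2,1/2;\mathcal D_{1/8}}\le C\gamma,\qquad \gamma=\sup|v|+\|f-F(A)\|_{k,1/2;\mathcal D_{1/4}}.$$

*Proof.* Write the equation as
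$$F'(A):\nabla^2v=g:=f-F(A)-\mathcal R(x,\nabla^2v),$$
where $\mathcal R(x,M)$ vanishes to second order at $M=0$. We bound $\|v\|_{j+2,1/2}$ by $C\gamma$ for $j=0,\dots,k$ in turn, on balls shrinking from $B_{1/4}$ to $B_{1/8}$. Note that $\gamma\le C$.

By Proposition 3.3, $\partial_M\mathcal R(x,\nabla^2v)=O(\varepsilon)$. This is the factor multiplying the highest derivatives of $v$ when $g$ is differentiated. The chain rule and the preceding step of the induction give
$$\|g\|_{j,1/2}\le C\varepsilon[v]_{j+2,1/2}+C\|v\|_{j+2}+C\gamma,\qquad \|g\|_j\le C\|v\|_{j+2}+C\gamma.$$
Given $r_1<r_2$, apply Theorem 2.1 on balls of radius comparable to $r_2-r_1$. Use (2.3) with $\ell$ a small multiple of a power of $r_2-r_1$. For small $\varepsilon$ we obtain, with a fixed exponent $J$,
$$[v]_{j+2,1/2;\mathcal D_{r_1}}\le\tfrac12[v]_{j+2,1/2;\mathcal D_{r_2}}+C(r_2-r_1)^{-J}\gamma.$$
The seminorms are finite, so iterating along radii with geometrically decreasing gaps absorbs the first term. Then (2.3) completes the step. ∎

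## 4. Estimates near the characteristic set

This section and the next prove the following a priori estimate.

**Theorem 4.1.** *Let $k\ge4\kappa$, and let $u$ be an admissible solution of (1.1) with $u-u_0\in\mathcal H^{k+2}_{2+\alpha}$. Then*
$$\|u-u_0\|_{\mathcal H^{k+2}_{2+\alpha}}+\sup_\Omega|Du|\le C,$$
*and $\nabla^2u$ takes values in a fixed compact subset of $\Gamma$. This set and $C$ depend only on $\mathbb G,F,\Omega,k$, $\min f$, and bounds for finitely many derivatives of $f,\varphi$.*

All constants in Sections 4 and 5 have this dependence. Since $k\ge4\kappa$, the solution is of Euclidean class $C^4$ on $\overline\Omega\setminus\Sigma$.

### 4.1. Barriers and the gradient bound

**Lemma 4.2.** *We have $|u-u_0|\le C|\rho|s^\alpha$ and $|Du|\le C$ in $\Omega$.*

*Proof.* By Lemma 2.4 and (2.5), $K\nabla^2\rho_\alpha\pm E\in\Gamma$ for large $K$. At an interior minimum of $u-u_0-K\rho_\alpha$ we would have
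$$\nabla^2u\ge A_0+(K\nabla^2\rho_\alpha+E).$$
At an interior maximum of $u-u_0+K\rho_\alpha$ we would have
$$A_0\ge\nabla^2u+(K\nabla^2\rho_\alpha-E).$$
By (2.2), both contradict $F(\nabla^2u)=F(A_0)$. This proves the first bound. In particular $|u-\varphi|\le C|\rho|$.

For small $h\in\mathbb G\setminus\{0\}$, consider $u(hx)-u(x)+K|h|\rho(x)$ on $\Omega\cap h^{-1}\Omega$. At an interior maximum, left invariance and (2.2) give
$$f(hx)+K|h|F(\nabla^2\rho(x))\le f(x),$$
which is impossible for large $K$. On the boundary, one of $x$ and $hx$ lies in $\partial\Omega$. So $\rho(x)$ and $\rho(hx)$ are both $O(|h|)$, and $|u(hx)-u(x)|\le C|h|$. Hence $u(hx)-u(x)\le C|h|$ throughout. This bounds all right invariant derivatives of $u$. ∎

### 4.2. Higher derivatives

**Proposition 4.3.** *There are $c,s_*>0$ such that*
$$\|(u-u_0)_{x,cs(x)}\|_{k+2,1/2}\le Cs(x)^{2+\alpha}\qquad\text{for }x\in\overline\Omega,\ 0<s(x)\le s_*.$$

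*Proof.* Take $N=2/\alpha$, and let $\mathcal K\subset\Gamma$ be a compact neighborhood of the values of $A_0$. Fix $\sigma$ as in Proposition 3.3. By (2.4), there is $c_1\le c_0$ such that $\rho_{x,r}/(rs(x))$ satisfies condition 1 of Definition 3.1 when $x\in\partial\Omega\setminus\Sigma$ and $r=c_1s(x)$.

Consider these boundary balls $B(x,r)$, together with the balls $B(x,r)\subset\Omega$ with $r=c_2s(x)$. If $c_2$ is small, the concentric balls of radius $r/16$ cover $\overline\Omega\setminus\Sigma$. On each ball put
$$v=r^{-2}(u-u_0)_{x,r},\qquad A=(\nabla^2u_0)_{x,r},\qquad \tilde f=f_{x,r}.$$
Lemma 4.2 gives
$$|v|\le\varepsilon:=C_1s(x)^\alpha,\qquad |\nabla v|\le C/s(x).$$
When $s(x)$ is small, (2.5) gives $A(0)\in\mathcal K$ and
$$|\nabla A|+|\nabla\tilde f|+\|\tilde f-F(A)\|_{k,1/2}\le Cs(x).$$
For small $s(x)$ we have $Cs(x)\le\sigma\varepsilon$ and $C/s(x)\le\varepsilon^{-N}$, so the configuration is flat. Proposition 3.4 gives $\|v\|_{k+2,1/2;\mathcal D_{1/8}}\le Cs(x)^\alpha$. ∎

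In particular, $\nabla^2u$ is bounded on $\{s\le s_*\}$, and $D^2u$ is bounded on $\{s_*/4\le s\le s_*\}$.

## 5. Estimates away from the characteristic set

Set $\Omega'=\{x\in\overline\Omega:s(x)\ge s_*/4\}$. With $F'=F'(\nabla^2u)$, write
$$L=F':\nabla^2,\qquad \mathcal F=\operatorname{tr}F'\ge F(I),\qquad |\xi|_F^2=F'\xi\cdot\xi.$$
We have $L\rho\ge\mu\mathcal F$, and $|Lg|\le C\mathcal F$ whenever $\nabla^2g$ is bounded. For a right invariant field $Y$, differentiation and concavity give
$$L(Yu)=Yf,\qquad L(Y^2u)\ge Y^2f. \tag{5.1}$$

### 5.1. Second derivatives at the boundary

Write $w=u-\varphi=\theta\rho$. The function $\theta$ is bounded and of class $C^3$ off $\Sigma$. On $\partial\Omega\setminus\Sigma$,
$$Dw=\theta D\rho,\qquad D^2w=\theta D^2\rho+2D\theta\odot D\rho,\qquad \nabla^2w=\theta\nabla^2\rho+2\nabla\theta\odot\nabla\rho. \tag{5.2}$$
Let $\nu=\nabla\rho/|\nabla\rho|$. Given $p\in\partial\Omega\cap\Omega'$, let $Z$ be the right invariant field equal to $X_{\nu(p)}$ at $p$. We work in $\Omega_p=\Omega\cap\{|x-p|<r_0\}$, with $r_0$ small and fixed, where $Z\rho\ge c$.

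**Lemma 5.1.** *The tangential Euclidean derivatives of $\theta$ are bounded on $\partial\Omega\cap\Omega'$.*

*Proof.* Rotate the basis of $V^1$ so that $\nu(p)=e_m$. Let $Y_1,\dots,Y_{n-1}$ be right invariant fields whose values at $p$ form a Euclidean orthonormal basis of $T_p\partial\Omega$. Put
$$M=\nabla^2u,\qquad \mathcal E=\sum_i|\nabla Y_iu|_F^2.$$

Expand $X_l=\sum_ic_{li}Y_i+c_lZ$, with smooth coefficients and $c_l(p)=\delta_{lm}$. Since $Du$ is bounded, so are the derivatives $[X_j,X_l]u$. Therefore
$$Me_l=\sum_ic_{li}\nabla Y_iu+c_l\nabla Zu+O(1). \tag{5.3}$$
Eliminating $\nabla Zu$, we find $|M\xi|_F^2\le C(\mathcal E+\mathcal F)|\xi|^2$ on the hyperplane spanned by the vectors $e_l-(c_l/c_m)e_m$, $l<m$.

By orthogonal invariance, $F'$ and $M$ have a common eigenbasis. Call their eigenvalues $F_i$ and $\lambda_i$. By the min-max principle, all but one of the numbers $F_i\lambda_i^2$ are at most $C(\mathcal E+\mathcal F)$. Since $F_i|\lambda_i|\le F_i+F_i\lambda_i^2$, the same holds for all but one of the $F_i|\lambda_i|$. The identity $\sum F_i\lambda_i=f$ controls the remaining one. Thus $|F'M|\le C(\mathcal E+\mathcal F)$. Now (5.3) with $l=m$ and the Cauchy–Schwarz inequality give
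$$|F'\nabla Zu|\le C(\mathcal E+\mathcal F). \tag{5.4}$$

Let $Y$ be one of the $Y_i$, and set $\widetilde Y=Y-(Y\rho/Z\rho)Z$. Then $\widetilde Y\rho=0$ and $\widetilde Yw=\rho\,\widetilde Y\theta$. By (5.1) and (5.4),
$$|L(\widetilde Yw)|\le C(\mathcal E+\mathcal F),\qquad L\sum_i(Y_iw)^2\ge\mathcal E-C\mathcal F.$$
On $\partial\Omega$ we have $Y_iw=\theta Y_i\rho=O(|x-p|)$. Choosing $K_1$, $K_2$, $K_3$ large in this order, the functions
$$\Psi_\pm=\pm\widetilde Yw+K_1\sum_i(Y_iw)^2-K_2|x-p|^2+K_3\rho$$
satisfy $L\Psi_\pm>0$ in $\Omega_p$ and $\Psi_\pm\le0$ on $\partial\Omega_p$. They vanish at $p$, so $Z\Psi_\pm(p)\ge0$. This says that $|Y\theta(p)|\le K_3$. ∎

**Lemma 5.2.** *We have $|D^2u|\le C$ on $\partial\Omega\cap\Omega'$.*

*Proof.* By (5.2) and Lemma 5.1, on this set
$$\nabla^2u=M'+R\,\nu\otimes\nu,\qquad|M'|\le C,$$
and it suffices to bound $R$. A lower bound follows from $\operatorname{tr}\nabla^2u>0$.

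Let $\mathcal C$ be the set of pairs $(a,b)$, with $a$ symmetric, such that
$$\operatorname{tr}a=1,\qquad b\ge0,\qquad a:M\ge bF(M)\quad\text{for all }M\in\Gamma.$$
It is compact and invariant under orthogonal conjugation of $a$. Its elements satisfy $a\ge0$ and $a:\nabla^2\rho\ge\mu$. Consider the compact set
$$\mathcal S=\{(x,a,b):x\in\partial\Omega\cap\Omega',\ (a,b)\in\mathcal C,\ a\nu(x)=0\},$$
and on it the function
$$J(x,a,b)=a:\nabla^2u-bf=a:(\nabla^2\varphi+\theta\nabla^2\rho)-bf.$$
We claim that $J\ge c>0$. We may assume $\mathcal S\neq\emptyset$. Let the minimum $J_0$, which is bounded, be attained at $(p,a,b)$.

We first bound $\nabla^2u(p)$. If $s(p)\le s_*$, Proposition 4.3 does this. Otherwise choose rotations $O_x$, smooth in $x$ near $p$, with $O_p=I$ and $O_x\nu(p)=\nu(x)$. Put $a_x=O_xaO_x^T$. Minimality gives
$$\theta\ge\Theta:=\frac{J_0+bf-a_x:\nabla^2\varphi}{a_x:\nabla^2\rho}\quad\text{on }\partial\Omega\text{ near }p,$$
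with equality at $p$. The function $\Theta$ has bounded derivatives. Hence $W=Zw-\Theta Z\rho$ is bounded, is nonnegative on $\partial\Omega$ near $p$, vanishes at $p$, and satisfies $|LW|\le C\mathcal F$. The maximum principle gives $W+K_1|x-p|^2-K_2\rho\ge0$ in $\Omega_p$. So $ZW(p)\le C$, that is, $Z^2u(p)\le C$. By (2.1), $\nabla^2u(p)$ is bounded.

Thus $M=\nabla^2u(p)$ lies in a fixed compact subset of $\Gamma$. As $F'>0$, there is a uniform $c>0$ such that $M+\nu\otimes\nu-cI\in\Gamma$ and $F(M+\nu\otimes\nu-cI)\ge F(M)$. Testing $(a,b)$ on this matrix gives $J_0\ge c$. The claim is proved.

Now suppose that $R_j\to\infty$ for a sequence of solutions and points $x_j$, with uniformly bounded data. Let $M_j=M_j'+R_j\nu_j\otimes\nu_j$ be the Hessians, and write $f_j=F(M_j)$. The pairs
$$(a_j,b_j)=\frac{(F'(M_j),1)}{\operatorname{tr}F'(M_j)}$$
belong to $\mathcal C$ by (2.2), and
$$a_j:M_j'-b_jf_j=-R_j\,a_j\nu_j\cdot\nu_j\le0.$$
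The left side is bounded. So any limit point $(a,b,\nu,M',f_*)$ satisfies $a\nu=0$ and $a:M'-bf_*\le0$. On the other hand, take rotations $O_j\to I$ with $O_j\nu=\nu_j$. The claim gives $(O_jaO_j^T):M'_j-bf_j\ge c$. In the limit this is a contradiction. ∎

### 5.2. Second derivatives in the interior

Let $Y$ be right invariant, with $|Y(0)|=1$. By (5.1), $L(Y^2u+K\rho)>0$ for large $K$. On the boundary of $\Omega'$, the function $Y^2u$ is bounded by Lemma 5.2 and Proposition 4.3. Hence, for every right invariant $Y$,
$$Y^2u\le C|Y(0)|^2\quad\text{in }\Omega'. \tag{5.5}$$
By (2.1), $\nabla^2u\le CI$. Since its trace is positive, $\nabla^2u$ is bounded. Together with Proposition 4.3, this shows that $\nabla^2u$ takes its values in a fixed compact convex set
$$\mathcal K_0=\{M\in\Gamma:|M|\le C,\ F(M)\ge\min f\}.$$
In particular, $L$ is uniformly elliptic in the horizontal directions, and all $X_iX_ju$ are bounded.

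The estimate (5.5) has a second consequence. Let $V$ be a right invariant field of bounded size, and let $\xi\in\mathbb R^m$. Given $x\in\Omega'$, choose a right invariant $Y$ equal to $\frac12X_\xi$ at $x$. At this point,
$$(V+Y)^2u=V^2u+X_\xi Vu+[V,Y]u+Y^2u.$$
The last two terms are $O(1+|\xi|^2)$, by Lemma 4.2 and (2.1). So (5.5) yields
$$(V+X_\xi)(Vu)\le C(1+|\xi|^2)\quad\text{in }\Omega',\quad\text{for all }\xi\in\mathbb R^m. \tag{5.6}$$

### 5.3. Continuity of the derivatives along the second layer

We need a quantitative form of Bony's propagation principle [Bo].

**Lemma 5.3.** *There is $R=R(\mathbb G)\ge2$ such that for all $\Lambda\ge1$ and $\eta\in(0,1)$ there is $c>0$ with the following property. Let $\Lambda^{-1}I\le a(x)\le\Lambda I$. Suppose that $W\ge0$ and $a:\nabla^2W\le c$ in $B_R$, and that $W\ge1$ on a ball $B(y,\eta)$ with $\|y\|\le1$. Then $W\ge c$ in $B_1$.*

*Proof.* After adding a small multiple of $R^2-|z|^2$ to $W$ and decreasing $c$, it suffices to treat the case $a:\nabla^2W\le0$.

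By [FS, Lemma 1.40], $y$ can be joined to any point of $B_1$ by a bounded number of integral arcs of the fields $\pm X_i$, each of length at most some $\ell=\ell(\mathbb G)$. So, for large $R$, it suffices to pass a positive lower bound from a ball centered at $y$ to a ball centered at $y\exp(hX_1)$, uniformly for $0\le h\le\ell$.

Use the coordinates $x=y\,\hat x\exp(x_1X_1)$, with $\hat x\in\{z_1=0\}$. In them $X_1=\partial_{x_1}$. Put
$$b=\eta_1^2\Big(1-\frac{x_1}{\ell+1}\Big)-|\hat x|^2,$$
with $\eta_1$ so small that the base $\{x_1=0,\ b\ge0\}$ lies in the first ball. Since $X_1b$ is a nonzero constant, $e^{Kb}-1$ is a strict subsolution in $\{b>0,\ x_1>0\}$ for large $K$. It vanishes on the boundary of this set outside the base. So a fixed positive multiple of it lies below $W$, which gives the required bound. ∎

**Proposition 5.4.** *For a fixed left invariant $T\in V^2$, the function $Tu$ has a modulus of continuity on $\{x\in\overline\Omega:s(x)\ge s_*/2\}$ that does not depend on $u$.*

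*Proof.* First let $p\in\partial\Omega$ with $s(p)\ge s_*/3$, and let $Y$ be a right invariant field of bounded size. By Lemma 5.2, $Yu$ is Lipschitz along $\partial\Omega$ near $p$. For every $\eta\in(0,1]$, the maximum principle in $\Omega_p$ gives
$$|Yu(x)-Yu(p)|\le\eta+C\eta^{-1}\big(|x-p|^2-K\rho(x)\big).$$
Hence $|Du(x)-Du(p)|\le C|x-p|^{1/2}$. It remains to find a modulus at points that stay a fixed distance from $\partial\Omega$.

Let $x_0$ be such a point, and normalize $T$ so that $\|\exp(\pm T)\|\le1$. Let $V$ be the right invariant field equal to $T$ at $x_0$, and put $w=Vu$. Then $|w|+|Lw|\le C$, and $w=Tu+O(r)$ on $B(x_0,r)$. Set $\omega(r)=\operatorname{osc}_{B(x_0,r)}w$. We claim that for every $\eta>0$ there is $c(\eta)>0$ such that, for uniformly small $r$,
$$\omega(Rr)\ge\eta\quad\Longrightarrow\quad\omega(r)\le\omega(Rr)-c(\eta).$$

Let $S=\sup_{B(x_0,Rr)}w$. Replacing $T$ by $-T$ if necessary, we may assume $w(x_0)\le S-\eta/2$. Let $\gamma:[0,r^2]\to\mathbb G$ be a horizontal curve from $0$, with constant speed and length at most $\eta_1r$. The curve $t\mapsto x_0\exp(tT)\gamma(t)$ has velocity $V+X_\xi$ with $|\xi|\le\eta_1/r$. Integrating (5.6) along all such curves gives
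$$w\le w(x_0)+Cr^2+C\eta_1^2\quad\text{on }B\big(x_0\exp(r^2T),\eta_1r\big).$$
For small $\eta_1$ and $r$, depending on $\eta$, the right side is at most $S-\eta/4$. Lemma 5.3, applied to $\frac4\eta(S-w)_{x_0,r}$, gives $w\le S-c(\eta)$ on $B(x_0,r)$. This proves the claim.

Since $\omega$ is bounded, it falls below $\eta$ after a number of steps depending only on $\eta$. ∎

### 5.4. Reduction to the Euclidean equation

**Proposition 5.5.** *There is $c>0$ such that $\|u\|_{k+2,1/2;\Omega\cap B(x,c)}\le C$ whenever $x\in\overline\Omega$ and $s(x)\ge s_*$.*

*Proof.* Let $\mathcal K\subset\Gamma$ be a compact neighborhood of $\mathcal K_0$, take $N=4$, and fix $\varepsilon,\sigma$ small enough for Proposition 3.4. We show that, at a uniform scale, $u$ differs from an explicit smooth function by a flat solution. We use the operator
$$\widetilde F(M)=\min_{M'\in\mathcal K_0}F'(M'):M.$$
It is concave and uniformly elliptic, and it equals $F$ on $\mathcal K_0$ by (2.2).

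*Boundary points.* We claim that there is $r_1>0$ with the following property. For every $p\in\partial\Omega$ with $s(p)\ge3s_*/4$, there is $\Phi=\varphi+q(z)\rho$, where $q$ is affine with coefficients bounded by $C$, such that
$$\Big(\frac{\rho_{p,r}}{rs(p)},\ (\nabla^2\Phi)_{p,r},\ f_{p,r},\ r^{-2}(u-\Phi)_{p,r}\Big)$$
is $(\varepsilon,\sigma,4)$-flat for $r=r_1$.

Suppose instead that this fails for solutions $u_j$, points $p_j$ and radii $r_j\to0$. The data may depend on $j$, within the fixed bounds. Put $\theta_j=\theta(p_j)$ and
$$U_j=r_j^{-2}(u_j-\varphi-\theta_j\rho)_{p_j,r_j}.$$
These functions vanish on the rescaled boundary, and $DU_j(0)=0$ by (5.2). Their second horizontal derivatives are uniformly bounded. After passing to a subsequence, the domains converge to a half space $\{\nu\cdot z<0\}$. The $U_j$, extended by zero, converge locally uniformly to a function $U$ with $|U|\le C\|y\|^2$.

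For left invariant $T\in V^i$ with $i\ge3$, Lemma 4.2 gives $TU_j=O(r_j^{i-2})$. For $T\in V^2$, Proposition 5.4 and $TU_j(0)=0$ give $TU_j\to0$ locally uniformly. Therefore $U$ depends only on $z$.

Let $A_*$ and $f_*$ be the limits of $\nabla^2(\varphi+\theta_j\rho)(p_j)$ and $f(p_j)$. By stability of viscosity solutions, $U$ solves the Euclidean equation
$$\widetilde F(A_*+D_z^2U)=f_*$$
in a half space of $\mathbb R^m$, with zero boundary values. Theorem 2.2 gives $U=(b\cdot z)(\nu\cdot z)$, with $|b|\le C$. The Hessians converge weakly and $\mathcal K_0$ is convex. Hence $A_*+D_z^2U\in\mathcal K_0$, and $F(A_*+D_z^2U)=f_*$.

Now take
$$\Phi_j=\varphi+\Big(\theta_j+\frac{b\cdot(z-z(p_j))}{s(p_j)}\Big)\rho.$$
Then $\nabla^2\Phi_j(p_j)\to A_*+D_z^2U$. The functions $r_j^{-2}(u_j-\Phi_j)_{p_j,r_j}$ tend to zero uniformly on the rescaled domains in $B_1$. Their horizontal gradients are bounded by a constant independent of $\varepsilon$, which we may assume is at most $\varepsilon^{-4}$. The remaining conditions of Definition 3.1 hold because $r_j\to0$. So the configuration is flat for large $j$, a contradiction.

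Proposition 3.4 now gives the required estimate near every point with $s\geq s_*$ lying within distance $r_1/16$ of $\partial\Omega$. Here we take $r_1$ small compared with $s_*$.

*Interior points.* For the remaining points we repeat the argument, with a new radius $r_2\ll r_1$. In place of $\varphi+\theta_j\rho$, subtract the affine function of the coordinates of the first two layers, centered at $x_j$, which matches $u_j(x_j)$ and the derivatives of $u_j$ along $V^1\oplus V^2$ at $x_j$. Its horizontal Hessian is zero. The limit $U$ again depends only on $z$, and now solves $\widetilde F(D_z^2U)=f_*$ in all of $\mathbb R^m$. By Theorem 2.2 it is a quadratic polynomial. Thus we obtain flatness with $\Phi$ a polynomial of degree two, and Proposition 3.4 applies. ∎

Lemma 4.2, Propositions 4.3 and 5.5, and the inclusion $\nabla^2u\in\mathcal K_0$ prove Theorem 4.1.

## 6. Solution of the Dirichlet problem

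### 6.1. The linearized operator

Fix $k\ge4\kappa$, and set
$$\mathcal X=\{v\in\mathcal H^{k+2}_{2+\alpha}:v=0\text{ on }\partial\Omega\},\qquad\mathcal Y=\mathcal H^k_\alpha.$$

**Lemma 6.1.** *Let $M\in\mathcal H^k_0$ be a matrix field with values in a compact subset of $\Gamma$. Then $F'(M):\nabla^2$ is an isomorphism from $\mathcal X$ onto $\mathcal Y$.*

*Proof.* For $t\in[0,1]$ let $L_t=(tF'(M)+(1-t)I):\nabla^2$. By (2.2) and Lemma 2.4, $L_t\rho_\alpha\ge cs^\alpha$. The maximum principle gives
$$|v|\le C\|L_tv\|_{\mathcal Y}\,|\rho_\alpha|\le C\|L_tv\|_{\mathcal Y}\,s^{2+\alpha}. \tag{6.1}$$
Theorem 2.1 on the balls $B(x,c_0s(x))$ then gives $\|v\|_{\mathcal X}\le C\|L_tv\|_{\mathcal Y}$, uniformly in $t$. By the method of continuity, it suffices to show that the sub-Laplacian $L_0$ is onto.

Given $g\in\mathcal Y$, let $v$ be the variational solution of $L_0v=g$ with zero boundary values. Since $g$ is bounded and $L_0\rho\ge c$, the weak maximum principle gives $|v|\le C|\rho|$. The function $v$ is a classical solution in $\Omega$ by [Fo], and it is continuous on $\overline\Omega$. So (6.1) and Theorem 2.1 apply to it, and $v\in\mathcal X$. ∎

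### 6.2. Schauder estimates

*Proof of Theorem 1.1.* Let $u_1,u_2$ be admissible solutions, continuous on $\overline\Omega$. By (2.2), $u_1-u_2+\eta\rho$ has no interior maximum when $\eta>0$. Letting $\eta\to0$ and exchanging $u_1$ and $u_2$ proves uniqueness.

Choose $K$ so large that $\nabla^2(\varphi+K\rho)\in\Gamma$ on $\overline\Omega$. For $t\in[0,1]$ put
$$f_t=(1-t)F(\nabla^2(\varphi+K\rho))+tf.$$
Let $\lambda_t$, $A_{0,t}$, $E_t$ and $u_{0,t}$ be the objects of Section 2.3 for the data $(f_t,\varphi)$. They depend smoothly on $t$, and $\lambda_0=K$.

Consider the open set of pairs $(t,v)\in[0,1]\times\mathcal X$ for which $\nabla^2(u_{0,t}+v)$ takes values in a compact subset of $\Gamma$. On it define
$$\mathcal N(t,v)=F(\nabla^2(u_{0,t}+v))-f_t=\Big(\int_0^1F'(A_{0,t}+\tau W)\,d\tau\Big):W,\qquad W=E_t+\nabla^2v.$$
The space $\mathcal H^k_0$ is a Banach algebra, stable under composition with smooth functions, and $\mathcal Y$ is a module over it. Since $W\in\mathcal Y$, the map $\mathcal N$ is of class $C^1$ with values in $\mathcal Y$. Its derivative in $v$ is invertible by Lemma 6.1.

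The set of $t$ for which $\mathcal N(t,\cdot)$ has a zero contains $t=0$, with $v=0$. It is open by the implicit function theorem. It is closed by Theorem 4.1 and local compactness, since the data $f_t$ satisfy uniform bounds. Thus (1.1) has an admissible solution $u=u_0+v$ with $\|v\|_{\mathcal X}+\sup|Du|\le C$.

This holds for every $k\ge4\kappa$, with the same $\alpha$. By uniqueness the solution does not depend on $k$, so $u\in C^\infty(\overline\Omega\setminus\Sigma)$.

Finally take $k=4\kappa$, and let $g=X^Iv$ with $|I|\le2$. Then $|g|\le Cs^\alpha$, so $g$ extends continuously by zero to $\Sigma$. Let $x,y\in\overline\Omega$. If $d(x,y)<c_0s(x)$, the weighted estimate gives
$$|g(x)-g(y)|\le Cs(x)^{\alpha-1/2}d(x,y)^{1/2}\le Cd(x,y)^\alpha.$$
Otherwise $s(x)+s(y)\le Cd(x,y)$, because $s$ is Lipschitz, and the same bound follows from $|g|\le Cs^\alpha$. Since $u_0$ is smooth, $\|u\|_{C^{2,\alpha}_H(\overline\Omega)}\le C$. ∎

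### 6.3. Necessity of the convexity condition

*Proof of Theorem 1.3.* Here $\rho$ is any defining function. Since $\operatorname{tr}\nabla^2u>0$, we have $u\le0$. Since $F(\nabla^2u)=1$ and $F$ vanishes on $\partial\Gamma$, we have $\nabla^2u\in\Gamma$ on all of $\overline\Omega$. Fix a boundary point and translate it to $0$.

Smooth bounded domains in groups of step two are NTA [MM]. So nearby points of $\Omega$ are joined inside $\Omega$ by horizontal curves of comparable length. Integrating twice along these curves gives
$$u=P_1+P_2+o(\|x\|^2)\quad\text{on }\overline\Omega,$$
where $P_i$ is a homogeneous polynomial of degree $i$ and $\nabla^2P_2=\nabla^2u(0)$. Write similarly $\rho=\rho_1+\rho_2+O(\|x\|^3)$.

Suppose that $0\in\Sigma$. Then $\rho_1=0$. Since $D\rho(0)\ne0$, we have $\rho_2=q(z)+\ell(x')$, where $\ell$ is a nonzero linear form on the second layer. The dilates of $\partial\Omega$ converge to the graph $\{\rho_2=0\}$, which projects onto all of $\mathbb R^m$. It follows first that $P_1=0$, and then that $P_2$ vanishes on this graph. Hence $P_2=\theta\rho_2$ for a constant $\theta$, and $\theta\ge0$ because $u\le0$. From $\theta\nabla^2\rho(0)\in\Gamma$ we conclude that $\theta>0$ and that (1.2) holds.

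Suppose that $0\notin\Sigma$, and normalize $\rho$ so that $\rho_1=\nu\cdot z$ with $|\nu|=1$. Dilating the boundary gives $P_1=\theta\rho_1$ with $\theta\ge0$. Applying the same argument to $u-\theta\rho$ gives $P_2-\theta\rho_2=(b\cdot z)(\nu\cdot z)$ for some $b$. Thus
$$\nabla^2u(0)=\theta\nabla^2\rho(0)+2\,b\odot\nu\in\Gamma.$$
If $\theta=0$, then $u\le0$ forces $b$ to be a nonpositive multiple of $\nu$. This contradicts $\operatorname{tr}\nabla^2u(0)>0$, so $\theta>0$. Finally, $2b\odot\nu\le\eta I+\eta^{-1}|b|^2\nu\otimes\nu$ for every $\eta>0$. Choosing $\eta$ with $\nabla^2u(0)-\eta I\in\Gamma$ gives (1.2). ∎

## References

[AT] F. Abedin, G. Tralli, *Boundary regularity for subelliptic equations in the Heisenberg group*, arXiv:2506.05151.

[BCC] A. Baldi, G. Citti, G. Cupini, *Schauder estimates at the boundary for sub-Laplacians in Carnot groups*, Calc. Var. Partial Differential Equations 58 (2019); arXiv:1610.03270.

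[BGM] A. Banerjee, N. Garofalo, I. H. Munive, *Higher order boundary Schauder estimates in Carnot groups*, Math. Ann. (2024); arXiv:2210.12950.

[BM] M. Bardi, P. Mannucci, *Comparison principles and Dirichlet problem for fully nonlinear degenerate equations of Monge–Ampère type*, Forum Math. 25 (2013).

[BLU] A. Bonfiglioli, E. Lanconelli, F. Uguzzoni, *Uniform Gaussian estimates for the fundamental solutions for heat operators on Carnot groups*, Adv. Differential Equations 7 (2002).

[Bo] J.-M. Bony, *Principe du maximum, inégalité de Harnack et unicité du problème de Cauchy pour les opérateurs elliptiques dégénérés*, Ann. Inst. Fourier 19 (1969).

[CC] L. Caffarelli, X. Cabré, *Fully Nonlinear Elliptic Equations*, Amer. Math. Soc., 1995.

[CNS1] L. Caffarelli, L. Nirenberg, J. Spruck, *The Dirichlet problem for nonlinear second-order elliptic equations I*, Comm. Pure Appl. Math. 37 (1984).

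[CNS3] L. Caffarelli, L. Nirenberg, J. Spruck, *The Dirichlet problem for nonlinear second order elliptic equations III*, Acta Math. 155 (1985).

[DGP] D. Danielli, N. Garofalo, A. Petrosyan, *The sub-elliptic obstacle problem: $C^{1,\alpha}$ regularity of the free boundary in Carnot groups of step two*, Adv. Math. 211 (2007).

[Fo] G. B. Folland, *Subelliptic estimates and function spaces on nilpotent Lie groups*, Ark. Mat. 13 (1975).

[FS] G. B. Folland, E. M. Stein, *Hardy Spaces on Homogeneous Groups*, Princeton Univ. Press, 1982.

[GaT] N. Garofalo, F. Tournier, *New properties of convex functions in the Heisenberg group*, Trans. Amer. Math. Soc. 358 (2006).

[Go] A. Goffi, *Interior a priori estimates for supersolutions of fully nonlinear subelliptic equations under geometric conditions*, arXiv:2305.17122.

[Gu] B. Guan, *Second-order estimates and regularity for fully nonlinear elliptic equations on Riemannian manifolds*, Duke Math. J. 163 (2014).

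[GM] C. E. Gutiérrez, A. Montanari, *Maximum and comparison principles for convex functions on the Heisenberg group*, Comm. Partial Differential Equations 29 (2004).

[GuT] C. E. Gutiérrez, F. Tournier, *Harnack inequality for a degenerate elliptic equation*, Comm. Partial Differential Equations 36 (2011).

[J1], [J2] D. Jerison, *The Dirichlet problem for the Kohn Laplacian on the Heisenberg group I, II*, J. Funct. Anal. 43 (1981).

[Kr] N. V. Krylov, *Boundedly inhomogeneous elliptic and parabolic equations in a domain*, Izv. Akad. Nauk SSSR Ser. Mat. 47 (1983).

[La] E. M. Landis, *Second Order Equations of Elliptic and Parabolic Type*, Amer. Math. Soc., 1998.

[MM] R. Monti, D. Morbidelli, *Regular domains in homogeneous groups*, Trans. Amer. Math. Soc. 357 (2005).

[Ne] G. Neelakantan Memana, *A regularity theorem for fully nonlinear maximally subelliptic PDE*, arXiv:2409.04344.

[Sa] O. Savin, *Small perturbation solutions for elliptic equations*, Comm. Partial Differential Equations 32 (2007).

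[SS] L. Silvestre, B. Sirakov, *Boundary regularity for viscosity solutions of fully nonlinear elliptic equations*, Comm. Partial Differential Equations 39 (2014).

[Tr] N. S. Trudinger, *On the Dirichlet problem for Hessian equations*, Acta Math. 175 (1995).

[W] C. Wang, *The comparison principle for viscosity solutions of fully nonlinear subelliptic equations in Carnot groups*, arXiv:math/0309078.

[Xu] C.-J. Xu, *Regularity for quasilinear second-order subelliptic equations*, Comm. Pure Appl. Math. 45 (1992).
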